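\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ph}{\mathcal{P}^{\mathrm{hor}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\title[Modular Forms and Complete Curves in Strata]{Modular Forms and Complete Curves in Strata of Abelian Differentials}
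\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that in positive characteristic projectivized strata of holomorphic differentials can contain complete curves. If the genus is large, then for all but finitely many primes $p$ every finite subset of the principal stratum over $\Fp$ lies on an irreducible complete curve. We deduce that almost all strata of large genus $g$ contain a complete curve in every characteristic $p\geq g$. The main step is a Koecher principle over $\CC$: on a stratum with sufficiently few multiple zeros, the holomorphic modular forms of each weight form a finite dimensional space, and all holomorphic functions on the projectivized stratum are constant. The existence of complete curves over $\CC$ remains open.
\end{abstract}
\maketitle

\section{Introduction}

Varieties are complex unless another ground field is named. For a partition $\mu=(m_1,\dots,m_n)$ of $2g-2$, the {\em stratum} $\cH(\mu)$ parametrizes pairs $(X,\omega)$, where $X$ is a smooth curve of genus $g$ and $\omega$ is a holomorphic differential with zeros of orders $m_1,\dots,m_n$. Its quotient by scaling is denoted by $\cP(\mu)$. For example, plane quartics with a marked hyperflex form the odd component of $\cP(4)$. A {\em modular form of weight $w$} on $\cH(\mu)$ is a regular function with $f(X,t\omega)=t^{-w}f(X,\omega)$, that is, a section of the $w$-th power of the tautological bundle $\cO(-1)$ on $\cP(\mu)$. No condition is imposed at the boundary.

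Hu \cite{Hu15} found a Siegel modular form of genus three that vanishes exactly where the two contact points of a bitangent come together. On a stratum the Hodge class is a positive multiple of $c_1(\cO(-1))$, so the reciprocal of Hu's form yields a nowhere vanishing form of negative weight on the odd component of $\cH(2,2)$. Such forms constrain the geometry of a stratum: since $\cO(-1)$ is ample on $\cP(\mu)$, a form of negative weight vanishes on every complete curve.

Whether any $\cP(\mu)$ contains a complete curve is a well-known question, see \cite[Sec.~6.2]{CY26}. The earlier results all point towards a negative answer. Gendron \cite{Gen20} showed by the maximum principle that $\cH(\mu)$ contains no complete curve. Chen \cite{Che24} proved that the strictly meromorphic projectivized strata are affine, as are a number of holomorphic ones of low genus. Mullane \cite{Mul26} excluded complete curves from every $\cP(\mu)$ with $g\leq5$, and from seven strata of genus six. In higher genus Chen \cite{Che26} showed that $\cO(-1)$ is not torsion on the non-hyperelliptic components, which is still compatible with affineness.

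Our main result is that in positive characteristic the answer is yes. Put
$$
q(\mu):=\sum_{m_i\geq2}\binom{m_i+1}{2},
$$
and call $\mu$ {\em nearly principal} if $q(\mu)+1\leq cg$, where $c>0$ is an absolute constant fixed in Section 4. Any fixed list of multiple zeros, completed by simple zeros, is nearly principal in large genus.

\begin{thm}\label{curves}
\begin{enumerate}
\item Let $\mu$ be nearly principal. For all but finitely many primes $p$, every finite subset of $\cP(\mu)_{\Fp}$ lies on an irreducible complete curve in $\cP(\mu)_{\Fp}$.
\item The principal stratum $\cP(1^{2g-2})_{\Fp}$ contains a complete curve whenever $g$ and $p$ exceed an absolute constant.
\item The proportion of partitions $\mu$ of $2g-2$ such that $\cP(\mu)_{\Fp}$ contains a complete curve for every prime $p\geq g$ tends to $1$ as $g\to\infty$.
\end{enumerate}
\end{thm}

Most of the work takes place over $\CC$, where it gives the following Koecher principle.

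\begin{thm}\label{koecher}
Let $\mu$ be nearly principal.
\begin{enumerate}
\item Every holomorphic function on $\cH(\mu)$ that is homogeneous of degree $-w$ is algebraic. These functions form a finite dimensional space, which is zero for $w<0$.
\item Every holomorphic or plurisubharmonic function on $\cP(\mu)$ is constant.
\item Every finite subset of $\cP(\mu)$ lies in the image of a finite morphism $T^\circ\to\cP(\mu)$, where $T^\circ$ is the complement of finitely many points in an irreducible normal compact complex surface.
\end{enumerate}
\end{thm}

We do not decide whether complete curves exist over $\CC$, since we do not know whether the compact surfaces in (3) can be chosen projective. Theorem \ref{koecher} does show that neither forms of negative weight nor plurisubharmonic functions can exclude them.

The proof compares the weight of a form with its order of pole along the boundary divisor $\Delta_0$. By the large genus asymptotics of Siegel--Veech constants, a form of weight $-w<0$ has a pole of order at least $w/20$ there (Section 2). On the other hand, a pole along $\Delta_0$ forces a pole along a divisor where two zeros collide, and the leading coefficient along that divisor is a form of lower weight on a smaller stratum (Sections 3 and 4). When this is repeated, the losses of weight add up like a harmonic series and eventually violate the first bound. The outcome is that all orders of poles are bounded linearly in the weight. In Section 5 we show, for an arbitrary smooth quasi-projective variety, that such a bound produces surfaces with negative definite boundary. In Section 6 we contract this boundary over $\Fp$.

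Several ingredients have precedents. Teichm\"uller curves were used to bound effective divisors by Chen \cite{Che11}, and to prove the extremality of collision divisors in compactified spaces by Gheorghita \cite{Ghe18} and Chen \cite{Che24}. Our test curves are built from the nef bundle studied by Keel \cite{Kee99}. Contractions special to positive characteristic were used to construct complete families of pointed curves by Zaal \cite{Zaa99} and Choi \cite{Cho23}.

\section{Preliminaries}

\subsection{Strata and Their Horizontal Boundary}

Moduli spaces are regarded as stacks, and divisor classes have rational coefficients. Let $\PP\EE$ be the bundle of lines in the Hodge bundle over $\overline{\cM}_g$. We write $\eta=c_1(\cO(-1))$ and $h=-\eta$. As usual $\lambda$ is the Hodge class, $\delta$ is the total boundary class, and $\kappa=12\lambda-\delta$.

Let $\Ph(\mu)\subset\PP\EE$ be the locus of stable differentials with zeros of type $\mu$ and non-zero residue at every node. The nodes can be opened independently by plumbing. Thus $\Ph(\mu)$ is smooth, and $\cP(\mu)$ is the complement in it of a reduced divisor of class $\delta$, see \cite{BCGGM}. If $g\geq3$ and $\mu$ has at least three simple zeros, then $\cP(\mu)$ is irreducible \cite{KZ03}. So is this boundary divisor, because the meromorphic stratum of type $(\mu,-1,-1)$ is connected \cite{Boi15}.

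After labeling the zeros, the relative dualizing sheaf over $\Ph(\mu)$ has class $\eta+\sum m_i\sigma_i$, where the $\sigma_i$ are disjoint sections. Restricting this class to $\sigma_i$, and squaring it, gives the relations of \cite{Che19}:
\begin{equation}\label{taut}
(m_i+1)\psi_i=\eta,\qquad \kappa=\kappa_\mu\eta,\qquad \kappa_\mu:=2g-2+\sum_{i=1}^n\frac{m_i}{m_i+1}.
\end{equation}
In particular the class $\kappa+\sum\psi_i$, which extends to an ample class on $\overline{\cM}_{g,n}$ \cite[Ch.~XIV]{ACG11}, restricts on the stratum to $(2g-2+n)\eta$.

\subsection{Modular Forms and Teichm\"uller Curves}

For a non-zero modular form $f$ we denote by $w(f)$ its weight, and by $\nu(f)\in\ZZ$ its order of pole along the boundary divisor of $\Ph(\mu)$.

\begin{lem}\label{teich}
There is a $g_1\geq100$ such that if $g\geq g_1$ and $\mu$ has at least three simple zeros, every non-zero modular form on $\cH(\mu)$ satisfies
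$$
w(f)\geq-20\max\{\nu(f),0\}.
$$
\end{lem}
\begin{proof}
The closure of a Teichm\"uller curve $C$ is a complete curve in $\Ph(\mu)$ \cite[Sec.~3]{CM12}. It has $\deg_C\eta>0$, and its sum of Lyapunov exponents is $\deg_C\lambda/\deg_C\eta$ \cite[Sec.~4]{CM12}. By \cite[Thm.~1]{EKZ14} this sum is also $\kappa_\mu/12+\pi^2c_{\rm area}(C)/3$, where $c_{\rm area}$ is the area Siegel--Veech constant. Hence \eqref{taut} gives
$$
\deg_C\delta=4\pi^2c_{\rm area}(C)\deg_C\eta.
$$

Teichm\"uller curves are dense, and there are only countably many proper affine invariant submanifolds \cite{EMM15}. Choose a Teichm\"uller curve $C_j$ on which $f$ is not identically zero and which lies in none of the first $j$ of these submanifolds. The $C_j$ equidistribute in the stratum \cite[Cor.~2.5]{EMM15}, so $c_{\rm area}(C_j)\to c_{\rm area}(\cH(\mu))$ by \cite{Doz19}. The class $w(f)\eta+\nu(f)\delta$ has non-negative degree on each $C_j$. Therefore
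$$
w(f)+4\pi^2c_{\rm area}(\cH(\mu))\,\nu(f)\geq0.
$$
Finally $c_{\rm area}(\cH(\mu))=\frac12+O(1/g)$, uniformly over all connected strata \cite{Agg19,CMSZ20}, and $2\pi^2<20$.
\end{proof}

\section{The Collision Divisors}

In this section and the next we assume $g\geq g_1$ and write
$$
\mu=(m_1,\dots,m_r,1^s),\qquad m_i\geq2,\qquad M:=m_1+\dots+m_r\leq g/4.
$$
The case $r=0$ is allowed.

\subsection{A Smooth Partial Compactification}

Consider the tuples $(X,x_1,\dots,x_r)$ where $X$ is an irreducible stable curve with at most one node, the $x_i$ are smooth points that may coincide, and $h^0(\omega_X(-\sum m_ix_i))=g-M$. They form a smooth irreducible stack. Let $Z=Z(\mu)$ be the projective bundle over it whose fiber is the space of lines in $H^0(\omega_X(-\sum m_ix_i))$. The map $Z\to\overline{\cM}_g$ is smooth, and the nodal curves form an irreducible divisor $Z_\delta$ of class $\delta$.

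Let $\pi$ be the universal curve over $Z$, with sections $\sigma_i$, and put $\psi_i=\sigma_i^*\omega_\pi$. The residual zeros of the differential form a divisor
$$
R=\dv\omega-\sum m_i\sigma_i,\qquad [R]=\omega_\pi+h-\sum m_i\sigma_i,
$$
which is finite and flat of degree $s$ over $Z$. The {\em collision divisors} of $Z$ are the discriminant $D$ of $R\to Z$, the divisors $T_i=\sigma_i^*R$, and the diagonals $\Delta_{ij}=\{x_i=x_j\}$. Let $Z^\circ$ be their complement.

We denote by $\cM'\subset\cM_g$ the open set of curves of gonality greater than $g/3$. The $k$-gonal locus has dimension at most $2g+2k-5$, so the complement of $\cM'$ has codimension at least $g/3$.

\begin{lem}\label{model}
The stack $Z$ is proper over $\cM'$. The collision divisors are Cartier divisors not containing $Z_\delta$, and
\begin{equation}\label{classes}
\begin{aligned}
T_i&=h+(m_i+1)\psi_i-\sum_{j\neq i}m_j\Delta_{ij},\\
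D&=2\kappa+(4g-4+s)h-2\sum m_i\psi_i-\sum m_iT_i.
\end{aligned}
\end{equation}
Moreover $Z^\circ$ is a finite \'etale cover of an open substack of $\Ph(\mu)$ whose complement has codimension at least two.
\end{lem}
\begin{proof}
On a smooth curve of gonality greater than $M+1$, Riemann--Roch shows that $|K-\sum m_ix_i|$ has the expected dimension and no base points, for every choice of the $x_i$. This applies to the curves in $\cM'$ and gives properness. It also applies to the normalization of a general nodal curve. On that nodal curve a general section of $\omega_X(-\sum m_ix_i)$ has non-zero residue, by counting dimensions, and by Bertini its residual zeros are simple and different from the $x_i$. Thus $Z^\circ$ meets $Z_\delta$.

The class of $T_i$ is the restriction of $[R]$ to $\sigma_i$. The class of $D$ is $-2c_1(\pi_*\cO_R)=\pi_*(R\cdot(R+\omega_\pi))$, and
$$
\pi_*(R\cdot\omega_\pi)=\kappa+(2g-2)h-\sum m_i\psi_i,\qquad
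\pi_*(R^2)=\pi_*(R\cdot\omega_\pi)+sh-\sum m_iT_i.
$$

If the residue vanishes, the fiber of $R$ passes through the node and is not reduced. Hence $Z^\circ$ is obtained from an open substack of $\Ph(\mu)$ by labeling the multiple zeros. This substack meets the irreducible boundary divisor. Its complement in $\cP(\mu)$ lies over $\cM_g\setminus\cM'$, and so has dimension at most $4g-4-g/3$, while $\dim\cP(\mu)=4g-4-M+r\geq 4g-4-g/4$.
\end{proof}

For $r=0$ the formula for $D$ is due to Korotkin and Zograf \cite{KoZ11}.

\subsection{Leading Coefficients}

Assume now that $M+2\leq g/4$. To each collision divisor $\Gamma$ we attach a partition $\mu_\Gamma$, obtained by merging two parts of $\mu$, and a number $a_\Gamma$:
$$
\begin{array}{c|c|c|c}
\Gamma&\text{parts merged}&a_\Gamma&q(\mu_\Gamma)-q(\mu)\\ \hline
D&1,\ 1&2/3&3\\
T_i&m_i,\ 1&1/(m_i+2)&m_i+1\\
\Delta_{ij}&m_i,\ m_j&1/(m_i+m_j+1)&m_im_j
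\end{array}
$$
There is a natural map $Z(\mu_\Gamma)\to Z(\mu)$. In the three cases it forgets the new double zero, keeps all the marked points, or repeats one of them. Over $\cM'$ its image is the support of $\Gamma$. Every prime divisor of $Z$ other than $Z_\delta$ meets the preimage of $\cM'$, so this support is irreducible. The restriction $\iota:Z^\circ(\mu_\Gamma)\to Z(\mu)$ dominates it and avoids all the other collision divisors.

A non-zero modular form $f$ on $\cH(\mu)$ therefore determines rational numbers $e_\Gamma=e_\Gamma(f)$ by
\begin{equation}\label{divf}
\dv_Z(f)=V-\sum_\Gamma e_\Gamma\Gamma-\nu(f)Z_\delta,
\end{equation}
where $V$ is effective and contains neither $Z_\delta$ nor the support of any $\Gamma$.

\begin{prop}\label{lead}
For each $\Gamma$ there are an integer $N>0$ and a non-zero modular form $f'$ on $\cH(\mu_\Gamma)$ with
$$
w(f')=N\big(w(f)-a_\Gamma e_\Gamma\big),\qquad \nu(f')\leq N\nu(f).
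$$
\end{prop}
\begin{proof}
We first check that $\iota^*\Gamma=-a_\Gamma\eta$, using \eqref{taut} for $\mu_\Gamma$ and \eqref{classes}. In the three cases we get
\begin{gather*}
\iota^*D=2(\kappa_{\mu_D}-\kappa_\mu)\eta=-\tfrac23\eta,\qquad
\iota^*T_i=-\eta+\tfrac{m_i+1}{m_i+2}\eta,\\
\iota^*\Delta_{ij}=-\iota^*\psi_i=-\tfrac1{m_i+m_j+1}\eta.
\end{gather*}
Hence $\iota^*V$ is an effective divisor of class $(w(f)-a_\Gamma e_\Gamma)\eta+\nu(f)\delta$. By Lemma \ref{model}, we can push it forward and take its closure to obtain an effective divisor on $\Ph(\mu_\Gamma)$ whose class is a positive multiple of this one. A further multiple is cut out by the required form.
\end{proof}

\section{Extension of Modular Forms to the Boundary}

We fix $c>0$ so small that every nearly principal $\mu$ satisfies
\begin{equation}\label{const}
g\geq g_1,\qquad 80e^{700}\big(q(\mu)+1\big)\leq g-1.
\end{equation}
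No attempt is made to optimize it. The aim of this section is the following bound.

\begin{thm}\label{poles}
If $\mu$ is nearly principal, every non-zero modular form on $\cH(\mu)$ satisfies
$$
w(f)\geq0,\qquad \nu(f)\leq35\big(q(\mu)+1\big)w(f).
$$
\end{thm}

\subsection{Test Curves in the Boundary}

Let $X$ be a smooth curve of genus $g-1$, and denote the points of $X^{r+2}$ by $(y,x_0,\dots,x_r)$. Let $K_y,K_0,\dots,K_r$ be the pullbacks of $K_X$ from the factors, and let $\Sigma$ be the sum of all the diagonals.

\begin{lem}\label{test}
Let $W\subset X^{r+2}\setminus\Sigma$ be a dense open set. There is a sequence of smooth projective curves $C\to X^{r+2}$ meeting $W$ such that, after dividing all degrees on each $C$ by a suitable positive number,
$$
K_y\cdot C\to2g-3,\qquad K_i\cdot C\to1\quad(0\leq i\leq r),\qquad\Sigma\cdot C\to0.
$$
\end{lem}
\begin{proof}
We add one coordinate at a time, starting from $C=X$ with $y$ the identity. Suppose that $y,x_0,\dots,x_{j-1}:C\to X$ have been constructed with degrees close to the stated ones, and that $C$ meets the projection of $W$. On $C\times X$ let $B$ be the sum of the pullback of $K_X$ and the $j+1$ graphs. For each graph $G$ we have $(K_X+G)\cdot G=0$. So $B\cdot G$ is the sum of the intersections of $G$ with the other graphs, which is non-negative and close to zero. In particular $B$ is nef. Its degree over $C$ is $2g-3+j$, and
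$$
B\cdot K_X=(K_y+K_0+\dots+K_{j-1})\cdot C
$$
is close to $2g-3+j$ as well. Let $C'$ be a general member of a large multiple of an ample $\QQ$-divisor close to $B$, and let $x_j$ be its projection to $X$. After we divide also by the degree of $C'\to C$, the old degrees are unchanged, $K_j\cdot C'$ is close to $1$, and the new diagonals have degree close to $0$.
\end{proof}

\begin{prop}\label{ineq}
Let $V$ be an effective $\QQ$-divisor on $Z$ that does not contain $Z_\delta$ and has class $ah+b\kappa+\nu\delta+\sum c_i\psi_i+\sum c_{ij}\Delta_{ij}$. Then
\begin{equation}\label{phi}
a\,q(\mu)+(2g-2)(b-\nu)+\sum c_i\geq0.
\end{equation}
\end{prop}
\begin{proof}
Take $X$ general. On $X^{r+2}$ consider the evaluation map between the vector bundles with fibers
$$
\cF=H^0(K_X+y+x_0),\qquad \cJ=\bigoplus_{i=1}^rH^0\big((K_X+y+x_0)|_{m_ix_i}\big).
$$
It is surjective off $\Sigma$; call its kernel there $\cK$. Gluing $y$ to $x_0$ defines a map $\PP\cK\to Z_\delta$, whose image is not contained in $V$ because $X$ is general. Under this map $\lambda$ and the $\Delta_{ij}$ pull back to zero, $\psi_i$ pulls back to $K_i$, and both $\kappa$ and $-\delta$ pull back to $K_y+K_0$. After scaling $V$ we see that $a\geq0$, and we obtain off $\Sigma$ a non-zero section of
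$$
\Sym^a\cK^\vee\otimes\cL,\qquad \cL=\cO\Big((b-\nu)(K_y+K_0)+\sum c_iK_i\Big).
$$
The cokernel $\mathcal G$ of $\cJ^\vee\to\cF^\vee$ is a coherent extension of $\cK^\vee$ to $X^{r+2}$. So for some fixed $N$ our section extends to a global section of $\Sym^a\mathcal G\otimes\cL(N\Sigma)$. Let $W$ be the open set off $\Sigma$ where it does not vanish.

Let $C$ be one of the curves of Lemma \ref{test}, and put $\cK_C=\ker(\cF_C\to\cJ_C)$. Then $\cK_C^\vee$ is $\mathcal G_C$ modulo torsion, so $\Sym^a\cK_C^\vee\otimes\cL(N\Sigma)$ has a non-zero section on $C$. Evaluation at $y$ gives an exact sequence
$$
0\to H^0(K_X)\otimes\cO\to\cF\to\cO(\{y=x_0\})\to0.
$$
Hence every subsheaf of $\cF_C$ has degree at most $\deg\cF_C$. It follows that every quotient of $\cK_C$ has degree at least $\deg\cK_C-\deg\cF_C\geq-\deg\cJ_C$, where
$$
\deg\cJ_C=\sum_{i=1}^r\Big(\binom{m_i+1}2K_i+m_i\{x_i=y\}+m_i\{x_i=x_0\}\Big)\cdot C\geq0.
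$$
Thus the maximal slope of $\cK_C^\vee$ is at most $\deg\cJ_C$. In characteristic zero, taking $\Sym^a$ multiplies the maximal slope by $a$. We conclude that
$$
a\deg\cJ_C+\deg_C\cL+N\,\Sigma\cdot C\geq0,
$$
and \eqref{phi} follows in the limit.
\end{proof}

\subsection{Passing to Strata of Higher Codimension}

\begin{prop}\label{step}
Put $q=q(\mu)$ and suppose that $20q\leq g-1$. If $f$ is a non-zero modular form with $\nu(f)>0$, then some $\Gamma\in\{D,T_1,\dots,T_r\}$ satisfies
$$
a_\Gamma e_\Gamma\geq\frac{q(\mu_\Gamma)-q}{35(q+1)}\,\nu(f).
$$
\end{prop}
\begin{proof}
Since $M\leq q$, we have $M+2\leq g/4$. Write $w=w(f)$ and $\nu=\nu(f)$, and set
$$
\theta=\max\Big\{0,\ \frac{2e_D}9,\ \frac{e_{T_i}}{(m_i+1)(m_i+2)}\ \ (1\leq i\leq r)\Big\}.
$$
By the table in Section 3.2 we must show that $\theta\geq\nu/(35(q+1))$. Adding non-negative multiples of $D$ and the $T_i$ to the divisor $V$ in \eqref{divf}, we get an effective $\QQ$-divisor not containing $Z_\delta$, of class
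$$
-wh+\nu\delta+\tfrac92\theta D+\theta\sum(m_i+1)(m_i+2)T_i+\sum e_{\Delta_{ij}}\Delta_{ij}.
$$
Substitute \eqref{classes} and apply Proposition \ref{ineq}. The contribution of $T_i$ to the left side of \eqref{phi} is $q+m_i+1$, which lies between $0$ and $2q$. That of $D$ is therefore at most $4g-4+(6g-6)q$. Since $\sum(m_i+1)(m_i+2)\leq4q$, we obtain
$$
(2g-2)\nu\leq-wq+\theta\big((g-1)(18+27q)+8q^2\big)\leq-wq+35(g-1)(q+1)\theta.
$$
By Lemma \ref{teich}, $-wq\leq20\nu q\leq(g-1)\nu$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poles}]
If $\nu(f)\leq0$, both assertions follow from Lemma \ref{teich}. So it suffices to exclude a form $f_0$ on $\cH(\mu_0)$, $\mu_0=\mu$, with
$$
\nu(f_0)>0,\qquad\rho_0:=-\frac{w(f_0)}{\nu(f_0)}>-\frac1{35(q(\mu)+1)}.
$$
We construct forms $f_j$ on strata $\cH(\mu_j)$ with $\nu(f_j)>0$, and write $q_j=q(\mu_j)$ and $\rho_j=-w(f_j)/\nu(f_j)$.

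Suppose $f_j$ is given and $20q_j\leq g-1$. Apply Proposition \ref{lead} to the divisor supplied by Proposition \ref{step}. This gives $f_{j+1}$ with $q_{j+1}>q_j$, with $\nu(f_{j+1})\leq N\nu(f_j)$, and with
$$
-w(f_{j+1})\geq N\nu(f_j)\Big(\rho_j+\frac{q_{j+1}-q_j}{35(q_j+1)}\Big).
$$
The bracket is positive, by assumption for $j=0$ and by induction afterwards. Lemma \ref{teich} now shows that $\nu(f_{j+1})>0$ and that
$$
20\geq\rho_{j+1}\geq\rho_j+\frac{q_{j+1}-q_j}{35(q_j+1)}>0.
$$
Summing from $j=1$ and using $t\geq\log(1+t)$, we find
$$
20\geq\frac1{35}\log\frac{q_{j+1}+1}{q_1+1}.
$$
Since $q_1+1\leq4(q_0+1)$, this gives $q_{j+1}+1\leq4e^{700}(q_0+1)$. By \eqref{const} we again have $20q_{j+1}\leq g-1$. The construction therefore continues forever and yields a bounded, strictly increasing sequence of integers $q_j$, which is absurd.
\end{proof}

For the principal stratum, the theorem says that the discriminant is separated from all other divisors by a gap.

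\begin{cor}
For large $g$, every prime divisor $F\neq D$ of $\PP\EE|_{\cM_g}$, of class $ah+b\lambda$, satisfies $a\leq\big(\frac{g-1}4-\frac1{25236}\big)b$.
\end{cor}
\begin{proof}
Over $\cM_g$ we have $D=(6g-6)h+24\lambda$. Up to a multiple, $F-\frac b{24}D$ is the divisor of a form of weight $w=\frac{g-1}4b-a$ with $e_D=b/24$. Theorem \ref{poles}, Proposition \ref{lead} and Lemma \ref{teich} give $\frac23e_D\leq701w$.
\end{proof}

\subsection{The Remaining Boundary Divisors}

Let $\mu$ be nearly principal. Label all the zeros, add a level three structure, and let $U$ be a connected component of the resulting space. It is a smooth quasi-projective variety, finite \'etale over $\cP(\mu)$. By the last sentence of Section 2.1 and resolution of singularities, $U$ is the complement of a reduced divisor $\Delta$ in a smooth projective variety $Y_0$ carrying an ample divisor $A$ whose restriction to $U$ is a positive power of $\cO(-1)$.

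\begin{prop}\label{bounded}
The sections of each power of $\cO(-1)$ on $U$ form a finite dimensional space, and there is an integer $b\geq0$ such that
\begin{equation}\label{K}
H^0(U,kA)=H^0\big(Y_0,k(A+b\Delta)\big)\qquad\text{for all }k\geq0.
\end{equation}
\end{prop}
\begin{proof}
Let $M'$ be the component of the level three cover of $\cM'$ dominated by $U$, and let $Z'\to M'$ be the pullback of $Z$. This morphism is proper, and $\CC(U)$ is a finite extension of $\CC(Z')$. For a modular form $f$ of weight $w$, Proposition \ref{lead} and Lemma \ref{teich} give
$$
a_\Gamma e_\Gamma\leq w+20\max\{\nu(f),0\}.
$$
By Theorem \ref{poles} there is thus an integer $b'$, independent of $f$, such that $f$ is a regular section on $Z'$ of the $w$-th power of $\cL=\cO(-1)\otimes\cO(b'\sum\Gamma)$. Fix a rational section $\tau\neq0$ of $\cO(-1)$ on $Z'$, and regard it also as a rational section of $\cL$.

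Normalizing the Satake compactification, we realize $M'$ as an open subset of a projective variety $S$ with complement of codimension at least two. Choose a transcendence basis of $\CC(Z')$ over $\CC(S)$, with $l$ elements, and let $\widehat Z$ be the normalization of $S\times\PP^l$ in $\CC(Z')$. The image in $S$ of a prime divisor of $\widehat Z$ has codimension at most one, so it meets $M'$. By properness, the birational map $\widehat Z\dashrightarrow Z'$ is defined in codimension one. Choose a Cartier divisor $G$ on $\widehat Z$ that dominates the pullback of the divisor of $\tau$ as a section of $\cL$. Then $f/\tau^w\in H^0(\widehat Z,wG)$.

Consequently, for each divisorial valuation $v$ of $\CC(U)$ there is a constant $C_v$ with $v(f/\tau^w)\geq-C_vw$ for all $f$. A section $u$ of $\cO(-w)$ on $U$ satisfies a monic equation whose coefficients are modular forms of weights $w,2w,\dots$. Hence $u=0$ if $w<0$, and $v(u/\tau^w)\geq-C_vw$ otherwise. Applying this to the components of $\Delta$ proves both assertions.
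\end{proof}

\section{Surfaces with Negative Definite Boundary}

\subsection{A General Criterion}

If the ring $\bigoplus H^0(U,kA)$ were finitely generated, it would define a compactification of $U$ with boundary of codimension at least two. We do not know finite generation. The following substitute holds for all varieties.

\begin{thm}\label{negdef}
Let $Y_0$ be a smooth projective variety of dimension $d\geq2$, let $\Delta$ be a reduced divisor, and put $U=Y_0\setminus\Delta$. Suppose that \eqref{K} holds for an ample divisor $A$ and some $b\geq0$. Then $U$ has a smooth projective compactification $Y$, with simple normal crossing boundary $\bigcup E_i$, and an ample divisor $P$ on $Y$, such that the matrix $(E_i\cdot E_j\cdot P^{d-2})$ is negative definite.
\end{thm}

We need a variant of Siu's inequality \cite[Thm.~2.2.15]{Laz04} in which the subtracted divisor need not be nef.

\begin{lem}\label{siu}
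Let $P$ be an ample $\QQ$-divisor on a smooth projective variety $Y$ of dimension $d\geq2$. Let $N=\sum n_iE_i\neq0$ be an effective $\mathbb R$-divisor with $N\cdot E_i\cdot P^{d-2}\geq0$ for all $i$. Then $P-tN$ is big for $0\leq t<P^d/(d\,N\cdot P^{d-1})$.
\end{lem}
\begin{proof}
The volume is of class $C^1$ on the big cone, and its derivative in the direction of a prime divisor is $d$ times the restricted volume \cite[Thm.~A, Cor.~C]{BFJ09}. So, as long as $\alpha=P-tN$ is big,
$$
\frac{\partial}{\partial t}\vol(P-tN)\geq-d\sum n_i\vol(\alpha|_{E_i}).
$$
If $\alpha|_{E_i}$ is big, Fujita approximation and the Khovanskii--Teissier inequality \cite[Thms.~11.4.4, 1.6.1]{Laz04} give
$$
\vol(\alpha|_{E_i})\,(P^{d-1}\cdot E_i)^{d-2}\leq(\alpha\cdot E_i\cdot P^{d-2})^{d-1}\leq(P^{d-1}\cdot E_i)^{d-1}.
$$
Thus $\vol(\alpha|_{E_i})\leq P^{d-1}\cdot E_i$ in every case. Integrating, we get $\vol(P-tN)\geq P^d-t\,d\,N\cdot P^{d-1}$ up to the first $t$ at which the volume vanishes.
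\end{proof}

\begin{proof}[Proof of Theorem \ref{negdef}]
Put $L=A+b\Delta$, $v=\vol(L)>0$, and $R_m=H^0(U,mA)=H^0(Y_0,mL)$. Let $\mathcal I_k$ be the asymptotic multiplier ideal of $kL$. It is trivial on $U$, and every section of $mkL$ vanishes along $\mathcal I_k^m$. After multiplying $A$ and $b$ by a large integer, the sheaf $\cO(kL+A)\otimes\mathcal I_k$ is globally generated for all $k\geq1$. For these facts see \cite[Thm.~11.1.8, Cors.~11.2.4, 11.2.13]{Laz04}.

Fix $k$ with $(1+2/k)^{d-1}(1-\frac1{2d})<1$. Let $Y\to Y_0$ be a log resolution of $\mathcal I_k$ and $\Delta$ that is an isomorphism over $U$, and write $\mathcal I_k\cO_Y=\cO(-F)$. We omit pullbacks from the notation. Choose an ample $\QQ$-divisor $A'$ on $Y$ with $A-A'$ effective and exceptional, and set
$$
P=L-\tfrac1kF+\tfrac1k(A+A').
$$
Then $P$ is ample, $P|_U=(1+2/k)A$, and $(1+2/k)L-P$ is effective. In particular
\begin{equation}\label{upper}
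P^d\leq(1+2/k)^dv.
\end{equation}

We claim that every effective $\QQ$-divisor $G$ on $Y$ with $G|_U\sim_\QQ aA$, $a>0$, satisfies
\begin{equation}\label{lower}
G\cdot P^{d-1}\geq av.
\end{equation}
Discarding boundary components and scaling, we may assume that $a$ is a sufficiently divisible integer and that $G$ is the closure of the zero divisor of some $u\in R_a$. For $m$ a positive multiple of $a$ we have $R_m=H^0(Y,m(L-F/k))$. Multiply by a section of $\frac mk(A+A')$ that vanishes on no component of $G$, and restrict to $G$. This gives a map $R_m\to H^0(G,mP)$. An element of its kernel is divisible by $u$ on $U$, and so lies in $uR_{m-a}$. Hence
$$
\dim R_m-\dim R_{m-a}\leq(G\cdot P^{d-1})\frac{m^{d-1}}{(d-1)!}+O(m^{d-2}).
$$
Summing over $m=a,2a,\dots$ proves \eqref{lower}.

Suppose now that the matrix $(E_i\cdot E_j\cdot P^{d-2})$ is not negative definite. Its off-diagonal entries are non-negative, so by Perron--Frobenius its largest eigenvalue has a non-negative eigenvector. This is a divisor $N$ as in Lemma \ref{siu}. Scaling and perturbing $N$, we find an effective $\QQ$-divisor $N'$ supported on the boundary, with $P-N'$ big and $N'\cdot P^{d-1}\geq P^d/(2d)$. Apply \eqref{lower} to an effective $G\sim_\QQ P-N'$. Together with \eqref{upper} this gives
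$$
(1+2/k)v\leq\Big(1-\frac1{2d}\Big)P^d\leq\Big(1-\frac1{2d}\Big)(1+2/k)^dv,
$$
contrary to the choice of $k$. A multiple of $P$ is the required divisor.
\end{proof}

\subsection{The Koecher Principle}

Let $U$ be as in Section 4.3, and let $Y$, $E_i$, $P$ be given by Theorem \ref{negdef}. For a finite set $\Xi\subset U$, intersect $d-2$ general divisors through $\Xi$ in a large multiple of $P$. By Bertini's theorem the result is a smooth irreducible surface $T\supset\Xi$, which meets the boundary transversally in irreducible curves $T\cap E_i$. Their intersection matrix is a positive multiple of $(E_i\cdot E_j\cdot P^{d-2})$, and so is negative definite.

\begin{proof}[Proof of Theorem \ref{koecher}]
By Grauert's criterion \cite{Gra62}, the curves $T\cap E_i$ can be contracted to finitely many points of a normal compact surface $\widehat T$. Taking $T^\circ=T\cap U$ proves (3).

Holomorphic and plurisubharmonic functions extend across isolated points of a normal surface \cite{GR56}, so they are constant on $T^\circ$. Any two points of $U$ lie on such a surface. This proves (2).

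For (1), by Theorem \ref{poles} and Proposition \ref{bounded} it remains to show that a holomorphic section $u$ over $U$ of a line bundle $\cL$ on $Y$ is algebraic. The direct image of $\cL|_T$ on $\widehat T$ is coherent. Near a contracted point, divide $u$ by a non-zero local section of this direct image. The quotient extends meromorphically by Levi's theorem, so $u|_T$ is meromorphic along the boundary. The same holds for all complete intersections close to $T$.

Near a general point of $T\cap E_i$ we can choose coordinates $(t,t',z)$ in which $E_i=\{t=0\}$ and the slices $z=\text{const}$ are open pieces of such complete intersections. Expand $u=\sum u_j(t',z)t^j$. For each $z$ the functions $u_j(\cdot,z)$ vanish for $j\ll0$. By Baire's theorem there is a $j_0$ with $u_j=0$ for all $j<j_0$. This bound on the pole order propagates along the connected manifold $E_i\setminus\bigcup_{l\neq i}E_l$ by the identity theorem. By Hartogs' theorem $u$ is then meromorphic on $Y$, and by GAGA it is algebraic.
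\end{proof}

\section{Complete Curves in Positive Characteristic}

Over any algebraically closed field, the stratum with labeled zeros is the closed subset of $\cM_{g,n}$ on which $\sum m_ix_i$ is a canonical divisor. These sets are the geometric fibers of a closed substack defined over $\ZZ$. Labeling does not affect the existence of complete curves.

We use Artin's theorem \cite[Thm.~2.9]{Art62}: on a smooth projective surface over $\Fp$, any collection of curves with negative definite intersection matrix can be contracted, and the contracted surface is {\em projective}.

\subsection{Nearly Principal Strata}

\begin{proof}[Proof of Theorem \ref{curves}(1)]
The varieties $U,Y_0,Y,E_i$, the divisors $A$ and $P$, and the finite surjection from $U$ to the labeled stratum are defined over a finitely generated subring of $\CC$. After localizing this ring, smoothness, geometric irreducibility, ampleness, finiteness and surjectivity hold in every fiber, and the intersection numbers are constant. The ring has an $\Fp$-point for all but finitely many $p$, and we work in such a fiber.

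Lift the given finite set to $\Xi\subset U$, and choose a surface $T\supset\Xi$ as in Section 5.2. Bertini's theorem for hypersurfaces of large degree is valid here. By Artin's theorem, $T\cap U$ is the complement of finitely many points in a projective surface. A general hypersurface section of large degree through $\Xi$ is irreducible and misses these points. It is a complete curve in $U$, and its image in the stratum is the required curve.
\end{proof}

Since $A$ is ample, $\eta$ has positive degree on these curves.

\subsection{Branched Covers}

We reach the other strata by the covering construction of Kodaira and Parshin, with additional branch sections obtained as in \cite{Zaa99,Cho23}. Fix a genus $g_0$ for which the principal stratum is nearly principal, and put $N=2g_0-2$. Fix $p_0>2$ such that the preceding proof applies to this stratum for all $p\geq p_0$.

\begin{lem}\label{cover}
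Let $p\geq p_0$ and $d<p$. Prescribe ramification profiles of degree $d$ over the $N$ zeros and over any number of further points, with even total ramification. Let $\mu$ have a part $2e-1$ for each point of index $e$ over a zero, and a part $e-1$ for each point of index $e>1$ over a further point. Then $\cP(\mu)_{\Fp}$ contains a complete curve.
\end{lem}
\begin{proof}
Start with a smooth family of genus $g_0$ over a smooth complete curve, lying in the principal stratum and having $\deg\eta>0$. By \eqref{taut} its $N$ zero sections have negative self-intersection. By Artin's theorem there is an irreducible complete curve disjoint from them, and it is not a fiber. After a finite base change it gives a new section, disjoint from the zeros and hence of self-intersection $-\deg\eta<0$. Repeating this, we obtain any number of further disjoint sections.

Over $\CC$, a connected cover with the prescribed profiles exists because $g_0\geq1$ and the total ramification is even \cite{Hus62}. Over $\ZZ[1/d!]$ the stack of such covers is finite \'etale over the connected stack of pointed base curves, see \cite{RW06}, and hence surjects onto it. After another finite base change we thus have a smooth family of these covers. The pulled back differentials have type $\mu$, since the ramification is tame. The family is not constant in $\cP(\mu)$, because $\deg\eta>0$.
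\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}(2) and (3)]
For (2), let $g\geq2g_0$ and $p\geq p_0$. Apply Lemma \ref{cover} to double covers that are unramified over the zeros and branched at $2g-4g_0+2$ further points.

For (3), let $n_k$ be the number of parts of $\mu$ equal to $k$, and put
$$
d=d(\mu)=\sum_{k\text{ odd}}\frac{k+1}2\Big\lfloor\frac{n_k}N\Big\rfloor.
$$
Then $d\leq(2g-2)/N<g$. Suppose that $d$ exceeds every part of $\mu$. Over each of the $N$ zeros prescribe $\lfloor n_k/N\rfloor$ points of index $(k+1)/2$, for every odd $k$. For each part $m$ of $\mu$ not yet accounted for, prescribe a further branch point with a single ramification point, of index $m+1$. The total ramification is $2g-2-Nd$, which is even. So for $g\geq p_0$, Lemma \ref{cover} gives a complete curve in $\cP(\mu)_{\Fp}$ for all $p\geq g$.

It remains to see that $d(\mu)$ exceeds the largest part for almost all partitions of $l=2g-2$. By Hardy and Ramanujan, the number of partitions is $\mathsf p(l)\sim e^{\pi\sqrt{2l/3}}/(4\sqrt3\,l)$. At most $l\,\mathsf p(l-\lceil l^{2/3}\rceil)=o(\mathsf p(l))$ of them have a part of size at least $l^{2/3}$. A partition with $d(\mu)\leq l^{2/3}$ is the union of a partition of size at most $2Nl^{2/3}$ and a partition in which each odd part occurs fewer than $N$ times. There are $e^{O(l^{1/3})}$ choices for the first. The generating function for the second is
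$$
\Phi(x)=\prod_{k\geq1}(1-x^k)^{-1}\prod_{k\text{ odd}}(1-x^{Nk}),\qquad
\log\Phi(e^{-t})\sim\frac{\pi^2}{6t}\Big(1-\frac1{2N}\Big)\quad(t\to0).
$$
The number of choices for it is therefore at most
$$
\inf_{t>0}e^{lt}\Phi(e^{-t})\leq\exp\Big((1+o(1))\,\pi\sqrt{\tfrac{2l}3\big(1-\tfrac1{2N}\big)}\Big).
$$
The product of the two counts is $o(\mathsf p(l))$, which completes the proof.
\end{proof}

\end{document}
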